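\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=72pt]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}\newcommand{\fL}{\mathfrak L}\newcommand{\fs}{\mathfrak s}
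\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\meas}{meas}

\title[Small solutions of systems of real inequalities]{On the least solution of a system of real Diophantine inequalities of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_1,\dots,F_R$ be real forms of degree $d\ge2$ with a non-singular common real zero, all of whose non-trivial real linear combinations have sufficiently large rank. We prove that the inequalities $|F_i(x)|<\eps$ have a non-zero integral solution of size $O(\eps^{-1000d^4R})$, whose direction may be prescribed to lie near the given zero. No irrationality or Diophantine condition is placed on the coefficients. The linear dependence of the exponent on $R$ is best possible. This extends the theorem of Birch and Davenport on diagonal quadratic forms to general systems of every degree in many variables. The proof combines the Davenport--Heilbronn method with Brauer's theorem on $p$-adic zeros and an iteration of the kind used by Schmidt and Maynard for fractional parts.
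\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $F=(F_1,\dots,F_R)$ be a system of real forms of degree $d$ in $n$ variables. A basic problem on Diophantine inequalities is to decide whether
\begin{equation}\label{eq:main}
\max_{1\le i\le R}|F_i(x)|<\eps
\end{equation}
has a solution $x\in\Z^n\setminus\{0\}$ for every $\eps>0$, and to bound the least solution in terms of $\eps$. For linear forms the answer is Dirichlet's theorem. For a single indefinite quadratic form the first question is the Oppenheim conjecture, settled by Margulis \cite{Mar89}, and the second asks for an effective version of it. In this paper we answer both questions for systems of any degree and of large rank. The bound is a power of $1/\eps$, and the exponent has the correct order of magnitude in the number of forms.

\subsection{The Theorems of Birch--Davenport and Schmidt}

\noindent Davenport and Heilbronn \cite{DH46} solved \eqref{eq:main} for an indefinite diagonal quadratic form in five variables. Their argument runs along a sequence of scales that depends on a continued fraction, and gives no polynomial bound for the solution. Birch and Davenport \cite{BD58} obtained the bound $|x|\ll\eps^{-2-\delta}$ for all such forms. They showed that the absence of small solutions forces many good rational approximations to the form, and then used small zeros of integral forms. Polynomial bounds for non-diagonal quadratic forms in at least five variables are due to Buterus, G\"otze, Hille and Margulis \cite{BGHM22}.

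For odd $d$, Schmidt \cite{Sch80} proved that \eqref{eq:main} has a solution with $|x|\ll\eps^{-\delta}$ once $n$ is large in terms of $d$, $R$ and $\delta$. His method has no counterpart in even degree, where a real solubility condition must enter, and it does not control the direction of $x$. To our knowledge, no polynomial bound valid for arbitrary real coefficients was known for non-diagonal systems of even degree, apart from a single quadratic form. This includes the cases of one quartic form and of two quadratic forms.

\subsection{Main Result: A Bound of Optimal Order in the Number of Forms}

\noindent The \emph{rank} $\rk\gamma$ of a form $\gamma$ is the codimension in $\C^n$ of the set $\{\nabla\gamma=0\}$. We write $|x|$ for the maximum norm.

\begin{theorem}\label{thm:main}
For all $d\ge2$ and $R\ge1$ there is a number $r_0=r_0(d,R)$ with the following property. Let $F_1,\dots,F_R$ be real forms of degree $d$ in $n$ variables such that
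\begin{equation}\label{eq:rank}
\rk(\alpha_1F_1+\dots+\alpha_RF_R)\ge r_0\qquad\text{for all }\alpha\in\R^R\setminus\{0\}.
\end{equation}
Let $\xi\in\R^n$ be a common zero at which the gradients $\nabla F_i$ are linearly independent, and let $\cC$ be an open cone containing $\xi$. Then for every sufficiently small $\eps>0$ the inequality \eqref{eq:main} has a solution $x\in\Z^n\cap\cC$ with
\begin{equation}\label{eq:bound}
0<|x|\ll_{F,\cC}\eps^{-1000d^4R}.
\end{equation}
\end{theorem}

The real linear combinations of the $F_i$ may include rational forms, or forms that are extremely well approximated by rational ones. In the first case the solution may be an exact zero.

Suppose that the $F_i$ define a non-singular complete intersection. Then the set $\{\nabla\gamma=0\}$ of a non-zero combination $\gamma$ meets the zeros of $R-1$ complementary combinations only at the origin. Hence $\rk\gamma\ge n-R+1$, and we obtain the following.

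\begin{corollary}
Let $n\ge r_0+R-1$. If the real forms $F_1,\dots,F_R$ of degree $d$ define a non-singular complete intersection with a real point, then
\[
\max_i|F_i(x)|<|x|^{-1/(1001d^4R)}
\]
has infinitely many solutions $x\in\Z^n$. In particular this applies to every non-singular indefinite real form in sufficiently many variables.
\end{corollary}

\begin{remark}\label{rem:sharp}
The exponent in \eqref{eq:bound} cannot be smaller than $R/d$, however large $r_0$ is. Let $G_0,\dots,G_R$ be sums of $r_0$ $d$-th powers in disjoint sets of variables, and put
\[
F_i=G_i-2^{i/(R+1)}G_0\qquad(1\le i\le R).
\]
The hypotheses of Theorem \ref{thm:main} hold with $\cC$ the positive orthant. The vector $(2^{i/(R+1)})_{1\le i\le R}$ is badly approximable, so
\[
\max_i|F_i(x)|\gg G_0(x)^{-1/R}\gg|x|^{-d/R}\qquad(x\in\Z^n\cap\cC).
\]
For even $d$ the bound $\max_i|F_i(x)|\gg|x|^{-d/R}$ holds for all non-zero $x\in\Z^n$, since $G_0(x)=0$ forces some $F_i(x)\ge1$. Thus for fixed $d$ the best exponent has exact order $R$. We do not determine its dependence on $d$.
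\end{remark}

\subsection{Related Work and Comments on the Hypotheses}

\noindent Freeman \cite{Fre03} treated systems of diagonal inequalities. M\"uller \cite{Mul08} treated systems of quadratic inequalities in which every real combination is irrational and has rank greater than $8R$, building on Bentkus and G\"otze \cite{BG97}. Rydin Myerson \cite{RM16,RM18,RM19} extended this approach to higher degree, for equations as well as inequalities. His results rest on a bound for an auxiliary multilinear inequality, which he proved for quadratic, cubic and generic systems. These works do not bound the least solution of \eqref{eq:main} by a power of $1/\eps$. For integral systems, Birch's theorem \cite{Bir62} was made quantitative by van Ittersum \cite{vI20}, with an exponent that depends on $n$.

Theorem \ref{thm:main} also contains a problem on fractional parts. Taking $F_i=G_i-\alpha_iy^d$ with $\alpha_i>0$ and a cone on which $y>0$, we find $1\le y\le X$ with $\max_i\|\alpha_iy^d\|\ll_\alpha X^{-c(d)/R}$. Exponents of order $1/R^2$ in this problem go back to Schmidt \cite{Sch77}. The order $1/R$ was reached by Maynard \cite{May21}; see also Lau \cite{Lau24}.

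\begin{remark}
Some rank condition is necessary. For suitable positive definite integral quadratic forms $Q_1,Q_2$ in any number $n\ge2$ of variables, the quartic $Q_1^2-2Q_2^2$ has non-singular real zeros, yet its absolute value is at least $1$ on $\Z^n\setminus\{0\}$. Moreover, the theorem produces zeros of integral systems, so $r_0$ must be large enough to ensure $p$-adic solubility. Our value of $r_0$ is very large, and we make no attempt to estimate it.
\end{remark}

\subsection{Sketch of Proof: Successive Rational Models}

\noindent Put $H\approx1/\eps$ and suppose that there is no small solution. As in \cite{BD58}, the Fourier integral that counts solutions then vanishes, so the exponential sum must be large at many points. Each such point is a real combination of the $F_i$ that is close to a rational form.

We collect the rational forms found so far in a space $V$, which is part of what we call a \emph{model}. We then count the points at which the forms of $V$ vanish exactly and the remaining forms are small. If this count vanishes too, we find new rational forms and enlarge $V$. This cannot happen more than $R$ times.

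The main difficulty is that the singular series of $V$ may be far smaller than the saving in Weyl's inequality. Passing to multiples of a common denominator $q$, as one does for fractional parts, does not help: it merely multiplies the forms by $q^d$. Instead we sum over the set of those $y$ for which all forms of $V$ with denominator dividing $q^d$ are integral on the whole progression $y+\Z qv$. Here $v$ is an auxiliary direction over which we average. This set has three useful properties.
\begin{enumerate}
\item Its singular series is close to $1$ when $q$ is suitably chosen.
\item It is a union of progressions. Hence the one-dimensional theory of Weyl sums gives rational approximations without any loss from its small density.
\item It is defined by boundedly many polynomial congruences. By Brauer's theorem its density is at least $q^{-O(1)}$, with an exponent independent of $n$. This is enough for the repulsion principle of \cite{BG97,Mul08,RM18}.
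\end{enumerate}

Each step increases $q$ and shortens the box. We show that this cost is at most a fixed power of $H$ times the number of new rational forms. These numbers multiply along the iteration, while repulsion bounds their product by $H^{4R}$. This gives an exponent linear in $R$. The idea of balancing cost against gain, and the use of sums of fractions to find a common denominator, are taken from Maynard \cite{May21}.

\section{Weyl Differencing and Repulsion}

\noindent Let $\cF$ be the space of real forms of degree $d$ in $n$ variables, with the Euclidean norm $|\gamma|$ of the coefficient vector. Its subspaces carry the induced Lebesgue measure. Let $\cF_\Z$ be the lattice of integral forms, and let $\den\rho$ be the least common denominator of the coefficients of a rational form $\rho$. We write $e(t)=e^{2\pi it}$, and $\|\cdot\|$ for the distance to the nearest integer or integer point.

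Let $\cP\subset\cF$ be the $R$-dimensional span of the $F_i$. We rescale $\xi$ so that $|\xi|=1/2$. The rank is lower semicontinuous, so we may fix a small $\kappa>0$ such that all non-zero forms in the closed cone
\[
\cK=\{\gamma\in\cF:\dist(\gamma,\cP)\le\kappa|\gamma|\}
\]
have rank at least $r_0$ and non-zero gradient at $\xi$. Fix a smooth $\omega\ge0$ with $\omega(\xi)>0$, supported in a small cube inside $\cC\cap(-1,1)^n\setminus\{0\}$. We choose the cube so small that $|\nabla\gamma|\gg|\gamma|$ on it for all $\gamma\in\cK$.

The proof is by contradiction.

\begin{assumption}\label{ass}
The integer $H$ is large, $X=H^{1000d^4R}$, and no $x\in\Z^n\cap\cC$ with $0<|x|\le X$ satisfies $\max_i|F_i(x)|<1/H$.
\end{assumption}

We put $\lambda=H^{1/(R+1)}$.

\medskip\noindent\emph{Convention on constants.} The letters $E,E',E_1,E_2,\dots$ and $M$ denote positive constants. Each depends only on $d$, $R$ and constants of this kind chosen before it, and never on $n$, $r_0$ or $F$. Every statement below holds once $r_0$ is large in terms of the constants that occur in it and $H$ is large in terms of all the data. Only finitely many such constants are used. Implied constants may depend on everything except $H$ and the quantities that vary with it.

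\subsection{The Multilinear Counting Functions}

\noindent For $\gamma\in\cF$ and $\mathbf x=(x_1,\dots,x_{d-1})\in(\R^n)^{d-1}$ put
\[
\Gamma_\gamma(\mathbf x)=\nabla\,\partial_{x_1}\cdots\partial_{x_{d-1}}\gamma\in\R^n,
\]
where $\partial_x$ is the derivative in direction $x$. This map is multilinear in $\mathbf x$ and linear in $\gamma$, and it has integer coefficients if $\gamma\in\cF_\Z$. For $Y\ge2$ let
\[
U_Y(\gamma)=Y^{-(d-1)n}\,\#\{\mathbf x\text{ integral}:\ |x_i|<Y,\ \|\Gamma_\gamma(\mathbf x)\|<1/Y\}.
\]

For a rational form $\rho$ let $b(\rho)$ be the density of the integral $\mathbf x$ with $\Gamma_\rho(\mathbf x)\in\Z^n$. Then $b(\rho)=\prod_pb_p(\rho)$, where $b_p(\rho)$ is the density of those $\mathbf x$ for which $\Gamma_\rho(\mathbf x)$ is $p$-integral. The factor $b_p(\rho)$ is unchanged if we add a $p$-integral form to $\rho$ or multiply $\rho$ by an integer prime to $p$. By periodicity,
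\begin{equation}\label{eq:Ub}
U_Y(\rho)\asymp b(\rho)\qquad\text{if }Y\ge\den\rho.
\end{equation}
Finally, put $\ell=\lfloor r_0/(d-1)\rfloor-1$.

\begin{lemma}\label{lem:U}
\begin{enumerate}
\item[(a)] Let $\phi$ be a real polynomial with $\deg(\phi-\gamma)<d$. Then
\[
\Big|Y^{-n}\sum_{y\in\Z^n}\omega(y/Y)e(\phi(y))\Big|^{2^{d-1}}\ll(\log Y)^nU_Y(\gamma).
\]
If $\phi$ is rational, the mean of $e(\phi)$ over a period is at most $b(\gamma)^{1/2^{d-1}}$ in absolute value.
\item[(b)] We have $U_Y(\gamma\pm\gamma')\gg U_Y(\gamma)U_Y(\gamma')$. For rational forms $\rho,\rho'$ and all integers $a,a'$ we have $b(a\rho+a'\rho')\gg b(\rho)b(\rho')$.
\item[(c)] For non-zero $\beta\in\cK$,
\[
U_Y(\beta)\ll\max\{(|\beta|Y^d)^{-1},\,|\beta|^{1/(d-1)}\}^{\ell}.
\]
If $\beta$ is also rational, then $b(\beta)\ll|\beta|^{\ell/(d-1)}$.
\end{enumerate}
\end{lemma}

Part (b) is an analogue of the subadditivity of analytic rank \cite{Lov19}. Part (c) follows the argument of \cite{RM18}.

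\begin{proof}
Part (a) is Weyl differencing; see \cite[\S2]{Bir62} and \cite[\S3]{RM18}. The weight is removed by partial summation.

For (b), let $L,L'$ be real $n\times n$ matrices, and let $B,B'$ be the sets of integral $|x|<Y$ with $\|Lx\|<\delta$ and $\|L'x\|<\delta$, respectively. Here $\delta\le1/Y$. Sort the pairs $(x,x')\in B\times B'$ according to the exact value of $x-x'$, the position of $x$ within cubes of side less than $Y$, and the positions of $Lx$ and $L'x'$ modulo one within cubes of side less than $1/(2Y)$. There are $O(Y^n)$ classes. Taking differences in the largest class gives $\gg Y^{-n}\#B\,\#B'$ vectors $|z|<Y$ with $\|Lz\|,\|L'z\|<1/(2Y)$.

Now start from the pairs of tuples counted by $U_Y(\gamma)U_Y(\gamma')$, and use this observation to merge $x_j$ with $x_j'$ for $j=1,\dots,d-1$ in turn. We obtain $\gg Y^{(d-1)n}U_Y(\gamma)U_Y(\gamma')$ tuples on which both $\|\Gamma_\gamma\|$ and $\|\Gamma_{\gamma'}\|$ are less than $1/(2Y)$. This proves the first claim. The second follows from \eqref{eq:Ub} with $Y$ large, because $b(a\rho)\ge b(\rho)$.

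For (c), apply Davenport's shrinking lemma \cite[Lemma 12.6]{Dav05} to each variable. For $1\le B\le Y$ it gives
\[
U_Y(\beta)\ll B^{-(d-1)n}\#\{\mathbf x\text{ integral}:\ |x_i|<B,\ \|\Gamma_\beta(\mathbf x)\|<B^{d-1}Y^{-d}\}.
\]
Take $B=c\min\{|\beta|Y^d,|\beta|^{-1/(d-1)}\}$ with a small constant $c$. Then $B\le Y$, and there is nothing to prove if $B<1$. All tuples in the box have $|\Gamma_\beta|<1/2$. So those that are counted satisfy $|\Gamma_\beta|<B^{d-1}Y^{-d}\le|\beta|B^{d-2}$. Proposition \ref{prop:aux} in Appendix A, applied to the forms of norm one in $\cK$, gives $U_Y(\beta)\ll B^{-\ell}$. The rational case follows from \eqref{eq:Ub} on letting $Y\to\infty$.
\end{proof}

\subsection{Separation of the Large Values}

\noindent Taking $\ell>(dR+1)E$ in Lemma \ref{lem:U}(c), we obtain the form in which repulsion will be used.

\begin{corollary}\label{cor:rep}
\begin{enumerate}
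\item[(a)] If $\beta\in\cK$ and $U_Y(\beta)\ge H^{-E}$, then $|\beta|\le\lambda Y^{-d}$ or $|\beta|\ge1/H$.
\item[(b)] If $\rho\in\cK$ is rational and non-zero, and $b(\rho)\ge H^{-E}$, then $|\rho|\ge1/H$.
\end{enumerate}
\end{corollary}

A non-zero rational form has norm at least $1/\den\rho$. Therefore
\begin{equation}\label{eq:inK}
\den\rho\le X^{2/3}\ \text{ and }\ \dist(\rho,\cP)\le X^{-1}\qquad\Longrightarrow\qquad\rho\in\cK.
\end{equation}

\section{The Rational Part: Models and Brauer's Theorem}

\subsection{Models and Their Size}

\noindent Let $\cB(E)$ be the set of rational forms $\rho$ with $|\rho|\le EH^2$ and $b(\rho)\ge H^{-E}$.

\begin{definition}\label{def:model}
A \emph{model} of dimension $k$ and level $E$, where $0\le k\le R$, consists of linearly independent rational forms $\rho_1,\dots,\rho_k$, a finite non-empty subset $\cS$ of their $\Q$-span $V$, a positive integer $q$, and a real number $1\le Y\le X$, such that:
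\begin{enumerate}
\item[(M1)] the $\rho_i$ and the elements of $\cS$ lie in $\cB(E)\cap q^{-d}\cF_\Z$;
\item[(M2)] $\dist(\gamma,\cP)\le H^{-2}Y^{-d}|\gamma|$ for all $\gamma$ in the real span $V_\R$;
\item[(M3)] $qX/Y\le(H^k\,\#\cS)^{65d^3}$.
\end{enumerate}
\end{definition}

In (M3) the left side is the cost of the model, and $\#\cS$ is its gain. The choice $k=0$, $\cS=\{0\}$, $q=1$, $Y=X$ is a model of level $1$.

\begin{lemma}\label{lem:size}
Every model of level $E$ satisfies $q^d\le X^{1/3}$ and $Y/q\ge X^{5/6}$.
\end{lemma}

\begin{proof}
By (M2) we have $V_\R\subset\cK$. Lemma \ref{lem:U}(b) and Corollary \ref{cor:rep}(b) show that the elements of $\cS$ are $1/H$-separated. They lie in a ball of radius $EH^2$ in a space of dimension at most $R$, so $\#\cS\le H^{4R}$. By (M3), $qX/Y\le H^{325d^3R}$. Both claims follow since $d\ge2$.
\end{proof}

Given $\gamma\in\cF$, we can subtract an integral combination $\sigma$ of $\rho_1,\dots,\rho_k$ so that the orthogonal projection of $\gamma-\sigma$ to $V_\R$ has norm at most $REH^2$. We call this \emph{reducing} $\gamma$. By Lemma \ref{lem:U}(b), $b(\sigma)\gg H^{-RE}$.

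\subsection{Absorbing the Exceptional Prime Powers}

\noindent Call a prime power $p^j$ \emph{exceptional} if $p^j\nmid q^d$ and some $\rho\in V$ satisfies $p^j\,\|\,\den\rho$ and $b_p(\rho)>p^{-jM}$. A model is \emph{$M$-saturated} if there is no exceptional prime power.

\begin{lemma}\label{lem:sat}
Given a model of level $E$ and a constant $M$, there is an $M$-saturated model of level $E'=E'(d,R,E,M)$ with the same $\rho_1,\dots,\rho_k$ and the same $Y$.
\end{lemma}

\begin{proof}
Let $L$ be a finite product of exceptional powers of distinct primes. For each of them choose a form as in the definition, and multiply it by the part of its denominator prime to $p$. The sum $\rho^*\in V$ of these forms has denominator $L$ and satisfies $b(\rho^*)\ge L^{-M}$. Put $m=\den(q^d\rho^*)=L/\gcd(L,q^d)$.

Reduce the forms $t\rho^*$ with $0\le t<m$. This gives a set $\cT\subset V$ of $m$ forms, pairwise incongruent modulo $q^{-d}\cF_\Z$. They have norm at most $REH^2$ and satisfy $b\gg L^{-M}H^{-RE}$. By Lemma \ref{lem:U}(b) and (c), their mutual distances are $\gg(L^{2M}H^{2RE})^{-(d-1)/\ell}$. For large $\ell$ this gives $m\le H^{3R}L^{1/2}$. Since $L\le q^dm$, we obtain
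\[
L\le H^{6R}q^{2d}\le X.
\]

In particular there are only finitely many exceptional prime powers. We may therefore take $L$ to be the product of the largest exceptional power of each prime. Replace $q$ by $qm$ and $\cS$ by $\cS+\cT$, which has $m\,\#\cS$ elements. Then (M2) and (M3) persist, and (M1) holds at a level $E'$ because $L\le X$. A prime power that is exceptional for $qm$ is exceptional for $q$. It would thus divide $L$, which divides $(qm)^d$. So there is none.
\end{proof}

\subsection{The Set of Summation}

\noindent Brauer's theorem \cite{Bra45}, with the bounds uniform in $p$ given in \cite{Woo98}, provides a number $\nu=\nu(d,R)$ with the following property. For every prime $p$, any $Rd(d+1)$ forms over $\Q_p$ of degrees between $1$ and $d$ in $\nu$ variables have a common non-trivial zero.

Given a model, consider the lattice $\Lambda=V\cap q^{-d}\cF_\Z$. It contains $\rho_1,\dots,\rho_k$, and $q^d\Lambda=V\cap\cF_\Z$. The order of $\rho\in V$ modulo $\Lambda$ is $\den(q^d\rho)$. For $v\in\Z^n$ put
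\[
\cZ_v=\{y\in\Z^n:\ \sigma(y+jqv)\in\Z\ \text{ for all }\sigma\in\Lambda,\ j\in\Z\}.
\]
This set is periodic modulo $q^d$ and invariant under translation by $qv$. It suffices to test the values $0\le j\le d$. Hence the indicator function of $\cZ_v$ is the mean of
\begin{equation}\label{eq:phases}
e\Big(\sum_{j=0}^d\sigma_j(y+jqv)\Big)\qquad\text{over }\sigma_0,\dots,\sigma_d\in\Lambda/q^d\Lambda .
\end{equation}
The part of degree $d$ of each of these phases lies in $\Lambda$. Let $\mu_v$ be the density of $\cZ_v$. For $\rho\in V$ let $\fs_v(\rho)$ be the mean of $e(\rho(y))$ over $y\in\cZ_v$, taken over a common period.

\begin{lemma}\label{lem:local}
We have $\mu_v\ge q^{-d\nu}$. If the model is $M$-saturated with $M\ge2^{d-1}(\nu+R+3)$, and $\rho\in V$ has order $m$ modulo $\Lambda$, then
\[
|\fs_v(\rho)|\le m^{-R-3}\qquad\text{and}\qquad b(\rho)\le m^{-M}.
\]
\end{lemma}

\begin{proof}
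Let $p^c\,\|\,q^d$. The set $\cZ_v$ is the intersection over $p$ of the sets $\cZ_{v,p}$ defined by
\[
G(y+jqv)\equiv0\pmod{p^c}\qquad(G\in V\cap\cF_\Z,\ 0\le j\le d).
\]
Its density is the product of their densities $\mu_{v,p}$.

Let $G$ run through a basis of $V\cap\cF_\Z$. The polynomials $G(y+jqv)-G(jqv)$ in $y$ have no constant term and at most $Rd(d+1)$ homogeneous parts in total. Since $q^d\mid G(jqv)$, every common $p$-adic integral zero of these parts satisfies the congruences above. So for all $y_1,\dots,y_\nu\in\Z_p^n$ there is a primitive $a\in\Z_p^\nu$ such that $\sum a_iy_i$ satisfies them. There are at most $p^{c\nu}$ classes $a$ modulo $p^c$. For each fixed primitive $a$, the point $\sum a_iy_i$ is uniformly distributed if the $y_i$ are independent and uniform. Hence $1\le p^{c\nu}\mu_{v,p}$, which proves the first claim.

Modulo $\Lambda$ we may write $\rho=\sum_{p\mid m}\rho^{(p)}$, where $\rho^{(p)}\in V$ has denominator $p^{c+s}$ and $p^s\,\|\,m$. By the Chinese remainder theorem, $\fs_v(\rho)$ is the product over $p\mid m$ of the means of $e(\rho^{(p)})$ on $\cZ_{v,p}$. Expand the indicator of $\cZ_{v,p}$ as in \eqref{eq:phases}. The part of degree $d$ of each resulting phase is a form in $V$ with denominator $p^{c+s}$. By saturation and Lemma \ref{lem:U}(a), the factor at $p$ has absolute value at most
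\[
p^{c\nu}\,p^{-(c+s)M/2^{d-1}}\le p^{-s(R+3)}.
\]
Finally, saturation gives $b_p(\rho)\le p^{-(c+s)M}$ for every $p\mid m$.
\end{proof}

\section{Fourier Analysis and Rational Approximants}\label{sec:fourier}

\noindent In this section we start from a model of level $E$ and make it $M$-saturated by Lemma \ref{lem:sat}. The constant $M$ is fixed in \eqref{eq:M} below. The forms $\rho_i$ still lie in $\cB(E)$, and the set $\cS$ enters only through Lemma \ref{lem:size}. For this reason the constant $E_1$ below does not depend on $M$.

\subsection{The Vanishing Integral and Its Major Arcs}

\noindent Let $\pi$ be the orthogonal projection onto $\cP$, and put $W=\cP\cap V_\R^\perp$. By (M2), $\pi$ is injective on $V_\R$, and $\cP$ is the orthogonal sum of $\pi V_\R$ and $W$. Let
\[
\cP'=V_\R\oplus W,
\]
and write $\gamma_W$ for the component of $\gamma\in\cP'$ in $W$. The space $\cP'$ has dimension $R$, and the inequality in (M2) holds for all its elements. In particular $\cP'\subset\cK$.

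Identify $W$ with $\R^{R-k}$ by means of an orthonormal basis $w_1,\dots,w_{R-k}$. Let $\psi$ be a smooth function on $\R^{R-k}$ with integral $1$, supported in the Euclidean ball of radius $(2\max_i|F_i|)^{-1}$ about the origin. Let $K=\widehat\psi$; if $k=R$, put $K=1$. For $\gamma\in\cF$ and $v\in\Z^n$ define
\[
S_v(\gamma)=\frac1{\mu_vY^n}\sum_{y\in\cZ_v}\omega(y/Y)\,e(\gamma(y)).
\]
This function is $\Lambda$-periodic, and $S_v\ll1$ because $q^d\le Y$.

\begin{lemma}\label{lem:vanish}
Under Assumption \ref{ass}, for every $v$,
\[
\int_{\cP'/\Lambda}S_v(\gamma)K(\gamma_W/H)\,d\gamma=0 .
\]
\end{lemma}

\begin{proof}
By orthogonality and Fourier inversion, a point $y\in\cZ_v$ can contribute only if $\omega(y/Y)\neq0$, all forms of $V$ vanish at $y$, and $(Hw_j(y))_j$ lies in the support of $\psi$. Such a point lies in $\cC$ and has $0<|y|\le Y$. Write $F_i=\pi\gamma+w$ with $\gamma\in V_\R$ and $w\in W$, so that $|\gamma|\ll1$ and $|w|\le|F_i|$. By (M2),
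\[
|F_i(y)|\le|(\pi\gamma-\gamma)(y)|+|w(y)|\le O(H^{-2})+\frac1{2H}<\frac1H .
\]
This is excluded by Assumption \ref{ass}.
\end{proof}

Let $\fM\subset\cP'/\Lambda$ be the set of the points $\rho+\beta$, where $\rho\in V$ has order at most $\lambda$ modulo $\Lambda$, and $\beta\in\cP'$ satisfies $|\beta|\le\lambda Y^{-d}$. There are at most $m^R$ classes $\rho$ of order $m$. Hence
\begin{equation}\label{eq:measM}
\meas\fM\ll\lambda^{2R+1}Y^{-dR}\le H^2Y^{-dR}.
\end{equation}
Distinct centres $\rho$ are at distance at least $q^{-d}\lambda^{-2}$, so the balls that make up $\fM$ are disjoint.

\begin{lemma}\label{lem:major}
Uniformly in $v$, we have $\operatorname{Re}\int_{\fM}S_v(\gamma)K(\gamma_W/H)\,d\gamma\gg Y^{-dR}$.
\end{lemma}

\begin{proof}
Put $I(\beta)=\int\omega(u)e(\beta(u))\,du$. Integration by parts gives $I(\beta)\ll_A(1+|\beta|)^{-A}$ for $\beta\in\cK$ and every $A$.

By Fourier inversion, $\int_\cP I$ is the density at the origin of the image of $\omega(u)\,du$ under the submersion given by an orthonormal basis of $\cP$. This density is positive since $F(\xi)=0$ and $\omega(\xi)>0$. As $H\to\infty$, the space $\cP'$ tends to $\cP$. Dominated convergence therefore gives
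\[
\int_{\beta\in\cP',\,|\beta|\le\lambda}I(\beta)\,d\beta=\int_\cP I+o(1).
\]

Let $\rho+\beta\in\fM$ with $\rho$ of order $m$. Split the sum into residue classes modulo $q^dm$, and compare each class with an integral. The error is $O(q^dm\lambda/Y)$, so by Lemma \ref{lem:size},
\[
S_v(\rho+\beta)=\fs_v(\rho)I(Y^d\beta)+O(X^{-1/3}).
\]
Also $K(\beta_W/H)=1+O(X^{-1})$. In view of \eqref{eq:measM}, these errors contribute $o(Y^{-dR})$. By Lemma \ref{lem:local}, the sum of $\fs_v(\rho)$ over the centres differs from $1$ by at most $\sum_{m\ge2}m^{-3}<1/4$.
\end{proof}

\subsection{Localization of the Minor Arcs}

\noindent Put $P=H^{11dR}$, and let $\overline S(\gamma)$ be the mean of $|S_v(\gamma)|$ over $v\in\{1,\dots,P\}^n$.

\begin{lemma}\label{lem:level}
Under Assumption \ref{ass} there are a number $1\le T\le H^{4R}$ and a set $\fL\subset(\cP'/\Lambda)\setminus\fM$ such that $\overline S\ge1/T$ on $\fL$ and
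\begin{equation}\label{eq:measL}
\meas\fL\gg TY^{-dR}/\log X .
\end{equation}
Every point of $\fL$ has a representative $\gamma\in\cP'$ with
\begin{equation}\label{eq:repr}
|\gamma|\le E_1H^2\qquad\text{and}\qquad U_Y(\gamma)\ge H^{-E_1},
\end{equation}
where $E_1$ depends only on $d$, $R$ and $E$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:vanish} and \ref{lem:major}, the integral of $\overline S(\gamma)|K(\gamma_W/H)|$ over the complement of $\fM$ is $\gg Y^{-dR}$. The torus $V_\R/\Lambda$ has measure $O(H^{2k})$, and $K$ decays rapidly. So the region $|\gamma_W|>H^2$ contributes $o(Y^{-dR})$.

The remaining region has measure $O(H^{2R})$. We may therefore also discard its points with $\overline S\le H^{-3R}Y^{-dR}$. A dyadic decomposition of the values of $\overline S$ gives \eqref{eq:measL} for some $1\le T\le2H^{3R}Y^{dR}$, with $|\gamma_W|\le H^2$ on $\fL$.

At each point of $\fL$ we have $|S_v|\ge1/T$ for some $v$. Insert \eqref{eq:phases} and use $\mu_v\ge X^{-\nu}$. By Lemma \ref{lem:U}(a), some representative $\gamma$ of the point satisfies
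\[
U_Y(\gamma)\gg(\log X)^{-n}(X^{\nu}T)^{-2^{d-1}}.
\]
Now reduce $\gamma$. By \eqref{eq:Ub} and Lemma \ref{lem:U}(b), we obtain \eqref{eq:repr}.

By Lemma \ref{lem:U}(b) and Corollary \ref{cor:rep}(a), two solutions of \eqref{eq:repr} are at distance at most $\lambda Y^{-d}$ or at least $1/H$. So the set of all solutions has measure $O(H^{3R}\lambda^RY^{-dR})$. Comparison with \eqref{eq:measL} gives $T\ll H^{3R}\lambda^R\log X$, and hence $T\le H^{4R}$.
\end{proof}

We now fix
\begin{equation}\label{eq:M}
M=2^{d-1}(\nu+R+3)+(R+1)(2E_1+1).
\end{equation}

\subsection{Weyl Sums along Progressions}

\noindent We use the following result of Baker \cite[Theorem 4]{Bak16}.

\begin{theorem}[Baker]\label{thm:baker}
Let $g\ge3$, let $\delta>0$ be small, and let $N$ be large in terms of $g$ and $\delta$. Suppose that
\[
\Big|\sum_{j\le N}e(\alpha_gj^g+\dots+\alpha_1j)\Big|\ge A>N^{1-\frac1{2g(g-1)}+\delta}.
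\]
Then there is an integer $1\le r\le N^\delta(N/A)^g$ with $\|r\alpha_i\|\le N^{\delta-i}(N/A)^g$ for $1\le i\le g$.
\end{theorem}

In the next lemma it is essential that the exponents involve neither $n$ nor $\nu$.

\begin{lemma}\label{lem:approx}
Let $1\le T\le H^{4R}$ and $Q_0=(HT)^{4d^3}$. If $\overline S(\gamma)\ge1/T$, then there is a rational form $\rho$ with
\[
\den(q^d\rho)\le Q_0\qquad\text{and}\qquad|\gamma-\rho|\le\tfrac12Q_0Y^{-d}.
\]
\end{lemma}

\begin{proof}
Put $J=\lfloor Y/(qP)\rfloor$, so that $J\ge X^{4/5}$. Since $\cZ_v+qv=\cZ_v$,
\[
S_v(\gamma)=\frac1{\mu_vY^n}\sum_{y\in\cZ_v}\frac1J\sum_{j\le J}\omega\Big(\frac{y+jqv}Y\Big)e\big(\gamma(y+jqv)\big).
\]
Only points with $|y|\le2Y$ contribute, and $\cZ_v$ contains $O(\mu_vY^n)$ of them.

There are $\gg P^n/T$ directions $v$ with $|S_v(\gamma)|\ge1/(2T)$. For each of them, partial summation gives a point $y$ and an integer $N\le J$ with
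\[
\Big|\sum_{j\le N}e\big(\gamma(y+jqv)\big)\Big|\gg J/T.
\]
The coefficient of $j^d$ in this phase is $q^d\gamma(v)$. We apply Theorem \ref{thm:baker} with $g=d+1$, $\alpha_g=0$ and $\delta$ so small that $X^\delta\le H^{1/2}$. Its hypotheses hold because $N\gg J/T$ and $J^{1/(4d^2)}\ge H^{200d^2R}$. We obtain an integer $r$ with
\[
1\le r\le HT^{d+1}\qquad\text{and}\qquad\|rq^d\gamma(v)\|\le\zeta:=HT^{d+1}J^{-d}.
\]

Put $\Delta=(HT)^{2d}\le H^{10dR}$. The same $r$ occurs for at least $P^n/\Delta$ directions $v$. Moreover,
\[
\Delta/P\le1/H\qquad\text{and}\qquad\zeta P^d\Delta^{2d^3}\le H^{24d^4R}J^{-d}\le1/H.
\]
Proposition \ref{prop:recur} in Appendix B therefore gives a rational form $\rho'$ with
\[
\den\rho'\ll\Delta^{d(d+1)}\le(HT)^{3d^3},\qquad|rq^d\gamma-\rho'|\ll\zeta(\Delta/P)^d\ll(HT)^{2d^2+d+1}q^dY^{-d}.
\]
The form $\rho=\rho'/(rq^d)$ has the required properties, since $3d^3+d+1<4d^3$.
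\end{proof}

\subsection{A Lower Bound for the Number of Approximants}

\begin{proposition}\label{prop:many}
Under Assumption \ref{ass} there is a non-empty set $\cA\subset\cB(E_2)\setminus V$ of forms that are pairwise incongruent modulo $V$, with the following property. The numbers
\[
Z=H\,\#\cA\qquad\text{and}\qquad Q=Z^{16d^3}
\]
satisfy $Z\le H^{4R}$, and for all $\rho\in\cA$,
\begin{equation}\label{eq:approx}
\den(q^d\rho)\le Q\qquad\text{and}\qquad\dist(\rho,\cP)\le QY^{-d}.
\end{equation}
\end{proposition}

\begin{proof}
For each point of $\fL$ take a representative $\gamma$ as in \eqref{eq:repr}, and let $\rho_\gamma$ be the form given by Lemma \ref{lem:approx}. Note that $Q_0\le X^{1/100}$.

If $\mathbf x$ is counted by $U_Y(\gamma)$, then $\|\Gamma_{\rho_\gamma}(\mathbf x)\|\ll Q_0/Y$. This bound is smaller than $1/\den\rho_\gamma$, so $\Gamma_{\rho_\gamma}(\mathbf x)$ is integral. Hence
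\[
b(\rho_\gamma)\asymp U_Y(\rho_\gamma)\ge U_Y(\gamma)\ge H^{-E_1},
\]
and $\rho_\gamma\in\cB(E_2)$ with $E_2=E_1+1$. Since $\dist(\gamma,\cP)\le E_1Y^{-d}$, we also have $\dist(\rho_\gamma,\cP)\le Q_0Y^{-d}$.

Suppose that $\sigma=\rho_\gamma-\rho_{\gamma'}$ lies in $V$. Then $b(\sigma)\gg H^{-2E_1}$. By Lemma \ref{lem:local} and \eqref{eq:M}, the order of $\sigma$ modulo $\Lambda$ is at most $\lambda$. The form $\beta=\gamma-\gamma'-\sigma$ lies in $\cP'$, has norm less than $1/H$, and satisfies $U_Y(\beta)\gg H^{-4E_1}$. Corollary \ref{cor:rep}(a) gives $|\beta|\le\lambda Y^{-d}$. Thus $\gamma-\gamma'\in\fM$.

The same argument with $\gamma'=\rho_{\gamma'}=0$ shows that $\rho_\gamma\in V$ would imply $\gamma\in\fM$. So no $\rho_\gamma$ lies in $V$, and each class of the $\rho_\gamma$ modulo $V$ accounts for at most one translate of $\fM$. By \eqref{eq:measM} and \eqref{eq:measL}, at least $T/H^3$ classes occur.

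Let $\cA$ consist of $\lceil T/H^3\rceil$ of the forms $\rho_\gamma$, taken from different classes. Then $Z\le H^{4R}$ and $HT\le Z^4$, so that $Q_0\le Q$.
\end{proof}

\section{Iteration: Enlarging the Model}

\noindent We keep the saturated model and the set $\cA$ of Section \ref{sec:fourier}. Note that $H\le Q\le X^{1/30}$ and $Y^{-d}\le X^{-5/3}$.

\subsection{Finding a Common Denominator}

\noindent If the approximants had many different denominators, their sums would give more well-separated forms than there is room for. This is our version of the expansion argument in \cite{May21}.

\begin{lemma}\label{lem:common}
There are an integer $r\le Q$ and a non-empty subset $\cA'\subset\cA$ such that $\den(q^d\rho)=r$ for all $\rho\in\cA'$, and
\begin{equation}\label{eq:Qgain}
Q\le(H\,\#\cA')^{32d^3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of values of $\den(q^d\rho)$ on $\cA$, and put $D=\#\mathcal D$. It suffices to prove $D\le Z^{1/2}$. For then the most frequent value gives $H\,\#\cA'\ge Z^{1/2}$.

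For each $r\in\mathcal D$ choose a form $\sigma_r\in\cA$ with $\den(q^d\sigma_r)=r$. Let $m$ be the least integer with $Z^m\ge H^{8R}$. Then $m\le8R$ and $Z^m\le H^{12R}$, so $Q^{2m}\le X^{1/5}$. We count the distinct sums $\sigma_{r_1}+\dots+\sigma_{r_m}$ in two ways.

\emph{Upper bound.} The difference of two such sums has denominator at most $q^dQ^{2m}\le X^{2/3}$. It lies within $2mQY^{-d}\le X^{-1}$ of $\cP$, and it satisfies $b\ge H^{-E_3}$. By \eqref{eq:inK} and Corollary \ref{cor:rep}(b), distinct sums are $1/H$-separated. Their projections to $\cP$ are then $1/(2H)$-separated and have norm $O(H^2)$. So there are $O(H^{3R})$ sums.

\emph{Lower bound.} Let $\tau$ be the largest number of divisors of a positive integer up to $X$, so that $\tau=H^{o(1)}$. Call a positive integer \emph{popular} if it divides at least $D/(m^2\tau)$ elements of $\mathcal D$. There are at most $m^2\tau^2$ popular integers. For a given $r\in\mathcal D$, at most $D/m^2$ elements $r'\in\mathcal D$ have $\gcd(r,r')$ unpopular. Hence for at least half of the tuples in $\mathcal D^m$, all the numbers $\gcd(r_i,r_j)$ with $i\ne j$ are popular.

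Let $s$ be the denominator of $q^d(\sigma_{r_1}+\dots+\sigma_{r_m})$. Each $r_i$ divides the least common multiple of $s$ and the other $r_j$. It therefore divides
\[
s\prod_{j\ne i}\gcd(r_i,r_j),
\]
a number not exceeding $Q^{2m}$. So a given sum arises from at most $(m^2\tau^2)^{m^2}\tau^m\ll H^{1/2}$ of these tuples. Thus there are $\gg D^mH^{-1/2}$ sums.

Comparing the two bounds gives $D^m\le H^{4R}\le Z^{m/2}$.
\end{proof}

\subsection{Linear Independence of the Approximants}

\noindent All forms in $\{\rho_1,\dots,\rho_k\}\cup\cA'$ have denominator dividing $q^dr\le X^{2/3}$. They have norm $O(H^2)$ and lie within $QY^{-d}$ of $\cP$.

\begin{lemma}\label{lem:indep}
These forms span a space of dimension at most $R$. If $\sigma_1,\dots,\sigma_l$ are linearly independent forms among them, then for all real $t_i$,
\begin{equation}\label{eq:indep}
\Big|\sum t_i\sigma_i\Big|\ge H^{-4R-2}\max|t_i|.
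\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{eq:indep} for $l\le R+1$. Suppose that it fails for some $t$ with $\max|t_i|=1$. One coordinate of $t$ is $\pm1$. Dirichlet's theorem, applied to the others, gives integers $1\le s\le H^{4R}$ and $a_i$ with $|st_i-a_i|\le H^{-4}$ for all $i$.

The form $\sigma=\sum a_i\sigma_i$ is non-zero and has norm $O(H^{-2})$. Its distance from $\cP$ is $O(H^{4R}QY^{-d})$, so $\sigma\in\cK$ by \eqref{eq:inK}. By Lemma \ref{lem:U}(b), $b(\sigma)\ge H^{-E_4}$. This contradicts Corollary \ref{cor:rep}(b).

If $l=R+1$, the projections $\pi\sigma_i$ are linearly dependent. Then $|\sum t_i\sigma_i|\ll QY^{-d}$ for some $t$ with $\max|t_i|=1$, contrary to \eqref{eq:indep}.
\end{proof}

\subsection{Comparison of Cost and Gain}

\begin{proposition}\label{prop:step}
Under Assumption \ref{ass}, if there is a model of dimension $k$ and level $E$, then there is a model of dimension greater than $k$ whose level depends only on $d$, $R$ and $E$.
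\end{proposition}

\begin{proof}
Saturate the model as in Section \ref{sec:fourier}, and take $r$ and $\cA'$ from Lemma \ref{lem:common}. Let $V'$ be the span of $V$ and $\cA'$. Extend $\rho_1,\dots,\rho_k$ to a basis of $V'$ by forms $\rho_{k+1},\dots,\rho_{k'}\in\cA'$. Since $\cA'$ is not contained in $V$, Lemma \ref{lem:indep} gives $k<k'\le R$. Put
\[
\delta=\min_{\max|t_i|=1}\dist\Big(\sum_{i>k}t_i\rho_i,\,V_\R\Big),\qquad\Theta=\max\{1,H^2/\delta\}.
\]
By \eqref{eq:indep}, $\Theta\le H^{4R+4}$. We define
\[
q'=qr,\qquad Y'=\frac{Y}{H\Theta Q}\ge1 .
\]

\emph{Condition (M2).} Let $\gamma=\gamma_0+\sum_{i>k}t_i\rho_i$ with $\gamma_0\in V_\R$. Then $|t_i|\le\Theta H^{-2}|\gamma|$, and hence $|\gamma_0|\ll\Theta|\gamma|$. By (M2) for $V$ and \eqref{eq:approx},
\[
\dist(\gamma,\cP)\ll\Theta Q\,H^{-2}Y^{-d}|\gamma|.
\]
So (M2) holds for $V'$ and $Y'$.

\emph{Condition (M1).} We construct a set $\cT\subset V'\cap\cB(E_5)\cap(q')^{-d}\cF_\Z$ of forms that are pairwise incongruent modulo $V$, with
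\begin{equation}\label{eq:T}
\#\cT\ge\max\{\#\cA',\Theta\}.
\end{equation}
If $\#\cA'\ge\Theta$, take $\cT=\cA'$. Otherwise $\Theta>1$, so $\delta=H^2/\Theta$. Let $t$ attain the minimum that defines $\delta$. For each integer $0\le s\le\Theta$, round $st$ to a nearest integer vector $a(s)$. These vectors are distinct, because one coordinate of $a(s)$ equals $s$ times a fixed sign. The forms $\sum_{i>k}a_i(s)\rho_i$ are therefore incongruent modulo $V$, and they lie within $(1+RE_2)H^2$ of $V_\R$. Let $\cT$ be the set of their reductions. By Lemma \ref{lem:U}(b) it has the required properties.

Now put $\cS'=\cS+\cT$. Then $\#\cS'=\#\cS\,\#\cT$. By Lemma \ref{lem:U}(b), (M1) holds at a level depending only on $d$, $R$ and $E$.

\emph{Condition (M3).} By \eqref{eq:Qgain} and \eqref{eq:T},
\[
rH\Theta Q\le H\Theta Q^2\le(H\,\#\cT)^{64d^3+1}.
\]
Consequently
\[
\frac{q'X}{Y'}=\frac{qX}{Y}\,rH\Theta Q\le(H^k\,\#\cS)^{65d^3}(H\,\#\cT)^{65d^3}\le(H^{k'}\,\#\cS')^{65d^3}.\qedhere
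\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}: Exhausting the Dimensions}

\noindent Start from the model of dimension $0$ and level $1$. The levels and all other constants that arise in $R+1$ successive applications of Proposition \ref{prop:step} depend only on $d$ and $R$. Choose $r_0$ large enough for all of them.

Let $H$ be sufficiently large in terms of $F$ and $\cC$. If Assumption \ref{ass} held, these applications would produce models of strictly increasing dimensions. This is impossible, since every model has dimension at most $R$. Hence there is an $x\in\Z^n\cap\cC$ with
\[
0<|x|\le H^{1000d^4R}\qquad\text{and}\qquad\max_i|F_i(x)|<1/H .
\]
Taking $H=\lceil1/\eps\rceil$ completes the proof. \qed

\appendix

\section{The Auxiliary Multilinear Inequality}

\noindent The counting function below was introduced by Rydin Myerson \cite{RM18}. We only need a saving that tends to infinity with the rank. The proof uses positivity under restriction to a subspace, as in Lovett's work over finite fields \cite{Lov19}.

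\begin{proposition}\label{prop:aux}
Let $m\ge1$, and let $\mathcal G$ be a compact set of real forms of degree $d\ge2$, all of rank at least $(d-1)m$. Uniformly for $\gamma\in\mathcal G$ and $B\ge1$,
\[
\#\{\mathbf x\text{ integral}:\ |x_i|\le B,\ |\Gamma_\gamma(\mathbf x)|\le B^{d-2}\}\ll B^{(d-1)n-(m-1)} .
\]
\end{proposition}

\begin{proof}
Let $g(x)=\exp(-\pi|x|_2^2)$, and for $t>0$ put
\[
\Phi_\gamma(t)=\int e(t\,\partial_{x_1}\cdots\partial_{x_d}\gamma)\prod_{i\le d}g(x_i)\,dx_i=\int g\big(t\,\Gamma_\gamma(\mathbf x)\big)\prod_{i<d}g(x_i)\,dx_i .
\]
On the unit cube around each tuple being counted we have $|\Gamma_\gamma|\ll B^{d-2}$. After rescaling by $B$, the count is therefore $O(B^{(d-1)n}\Phi_\gamma(B))$. It remains to prove
\begin{equation}\label{eq:Phi}
\Phi_\gamma(t)\ll t^{-(m-1)}\qquad(t>0,\ \gamma\in\mathcal G).
\end{equation}

We use induction on $d$. For $d=2$ we have $\Phi_\gamma(t)=\prod_i(1+t^2\mu_i^2)^{-1/2}$, where the $\mu_i$ are the eigenvalues of the Hessian. By compactness at least $m$ of them satisfy $|\mu_i|\gg1$, and \eqref{eq:Phi} follows.

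Let $d\ge3$. It suffices to prove \eqref{eq:Phi} in a neighbourhood of a given $\gamma$. Put $s=n-\rk\gamma$. The cone
\[
\Sigma=\{(x,h)\in\C^{2n}:\nabla(\partial_h\gamma)(x)=0\}
\]
meets the diagonal $x=h$ in the set $\{\nabla\gamma=0\}$, by Euler's identity. Every component of $\Sigma$ contains the origin, so $\dim\Sigma\le n+s$. Hence the $h$ whose fibre in $\Sigma$ has dimension at least $s+m$ form a closed cone of dimension at most $n-m$. The complexification of a generic real subspace $L\subset\R^n$ of dimension $m$ meets this cone only at the origin. For such an $L$,
\[
\rk\partial_h\gamma\ge\rk\gamma-m+1\ge(d-2)m\qquad(h\in L\setminus\{0\}).
\]
By semicontinuity, the bound $\rk\partial_h\gamma'\ge(d-2)m$ holds for all $\gamma'$ in a compact neighbourhood of $\gamma$ and all unit vectors $h\in L$. These forms $\partial_h\gamma'$ make up a compact set of forms of degree $d-1$.

In the second expression for $\Phi_{\gamma'}$, replace $\Gamma_{\gamma'}$ by its orthogonal projection to $L$. This can only increase the integrand. Writing the resulting Gaussian as a Fourier integral over $L$ and applying the inductive hypothesis, we find
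\[
\Phi_{\gamma'}(t)\le\int_L\Phi_{\partial_h\gamma'}(t)\,g(h)\,dh\ll\int_L(t|h|_2)^{-(m-1)}g(h)\,dh\ll t^{-(m-1)}.\qedhere
\]
\end{proof}

\section{Forms That Are Often Close to Integers}

\noindent Statements of the following type are standard; compare \cite[\S4]{GT12}. We give a proof because we need exponents that do not depend on $n$.

\begin{proposition}\label{prop:recur}
Let $\phi\in\cF$, let $P$ be a positive integer, and let $\Delta\ge1$ and $\zeta>0$. Suppose that $\|\phi(v)\|\le\zeta$ for at least $P^n/\Delta$ points $v\in\{1,\dots,P\}^n$. If $\Delta/P$ and $\zeta P^d\Delta^{2d^3}$ are sufficiently small in terms of $d$ and $n$, then there is a rational form $\rho$ with
\[
\den\rho\ll_{d,n}\Delta^{d(d+1)}\qquad\text{and}\qquad|\phi-\rho|\ll_{d,n}\zeta(\Delta/P)^d .
\]
\end{proposition}

\begin{proof}
Call the points $v$ of the hypothesis \emph{good}, and let $\Omega=\{1,\dots,4dn\}^n$. A non-zero polynomial of degree at most $d$ in each variable is non-zero on a proportion at least $(1-1/(4n))^n\ge3/4$ of $\Omega$. So the coefficients of any such polynomial are fixed rational linear combinations of its values on any set containing at least half of $\Omega$. Let $D_0=D_0(d,n)$ be a common denominator for all these combinations.

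Let $h\in\Omega$. The cube $\{1,\dots,P\}^n$ meets $O(P^{n-1})$ progressions $z+\Z h$, each in at most $P$ consecutive terms. One of them therefore contains $\gg P/\Delta$ good points $z+th$. For any distinct $t_0,\dots,t_d$, Lagrange interpolation gives
\begin{equation}\label{eq:lagr}
\phi(h)=\sum_{i=0}^d\frac{\phi(z+t_ih)}{\prod_{j\ne i}(t_i-t_j)},
\end{equation}
and the same identity holds for every form of degree $d$.

First choose good points with all $|t_i-t_j|\ll\Delta$. Then $\phi(h)=a(h)+O(\zeta)$, where $a(h)$ is a rational number with denominator $r_h\ll\Delta^{d(d+1)/2}$. Consider a difference of order $d+1$ of the function $a$ on $\Omega$ in a coordinate direction. It is $O(\zeta)$, and it is a rational number with denominator $O(\Delta^{d(d+1)(d+2)/2})$. So it vanishes. Thus $a$ is the restriction of a rational polynomial $\rho$ of degree at most $d$ in each variable, and the coefficients of $\phi-\rho$ are $O(\zeta)$.

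Let $s$ be the least common denominator of the coefficients of $\rho$, and let $p^c\,\|\,s$. Then $p^c\mid D_0r_h$ for more than half of the $h\in\Omega$. Otherwise the remaining values would show that $p^c\nmid s$. It follows that
\[
s^{\#\Omega/2}\le\prod_{h\in\Omega}D_0r_h,
\]
and hence $s\ll\Delta^{d(d+1)}$. Since $s\zeta$ is small, $\rho$ has no monomials of degree other than $d$.

At a good point $v$ we have $|(\phi-\rho)(v)|\ll\zeta P^d$, so $\|\rho(v)\|<1/s$. Thus $\rho(v)$ is an integer, and $|(\phi-\rho)(v)|=\|\phi(v)\|\le\zeta$. Now apply \eqref{eq:lagr} to $\phi-\rho$, choosing good points with $|t_i-t_j|\gg P/\Delta$ for $i\neq j$. This gives $(\phi-\rho)(h)\ll\zeta(\Delta/P)^d$ for all $h\in\Omega$. The same bound follows for the coefficients.
\end{proof}

\begin{thebibliography}{BGHM22}

\bibitem[Bak16]{Bak16} R.~C. Baker, \emph{Small fractional parts of polynomials}, Funct. Approx. Comment. Math. \textbf{55} (2016), 131--137.

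\bibitem[BG97]{BG97} V. Bentkus and F. G\"otze, \emph{On the lattice point problem for ellipsoids}, Acta Arith. \textbf{80} (1997), 101--125.

\bibitem[Bir62]{Bir62} B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem[BD58]{BD58} B.~J. Birch and H. Davenport, \emph{On a theorem of Davenport and Heilbronn}, Acta Math. \textbf{100} (1958), 259--279.

\bibitem[Bra45]{Bra45} R. Brauer, \emph{A note on systems of homogeneous algebraic equations}, Bull. Amer. Math. Soc. \textbf{51} (1945), 749--755.

\bibitem[BGHM22]{BGHM22} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. \textbf{227} (2022), 857--961.

\bibitem[Dav05]{Dav05} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.

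\bibitem[DH46]{DH46} H. Davenport and H. Heilbronn, \emph{On indefinite quadratic forms in five variables}, J. London Math. Soc. \textbf{21} (1946), 185--193.

\bibitem[Fre03]{Fre03} D.~E. Freeman, \emph{Systems of diagonal Diophantine inequalities}, Trans. Amer. Math. Soc. \textbf{355} (2003), 2675--2713.

\bibitem[GT12]{GT12} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2) \textbf{175} (2012), 465--540.

\bibitem[Lau24]{Lau24} C.~F. Lau, \emph{Simultaneously small fractional parts of polynomials}, arXiv:2407.01611.

\bibitem[Lov19]{Lov19} S. Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. 2019, Paper No. 7.

\bibitem[Mar89]{Mar89} G.~A. Margulis, \emph{Discrete subgroups and ergodic theory}, in: Number theory, trace formulas and discrete groups (Oslo, 1987), Academic Press, 1989, 377--398.

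\bibitem[May21]{May21} J. Maynard, \emph{Simultaneous small fractional parts of polynomials}, Geom. Funct. Anal. \textbf{31} (2021), 150--179.

\bibitem[M\"ul08]{Mul08} W. M\"uller, \emph{Systems of quadratic Diophantine inequalities and the value distribution}, Monatsh. Math. \textbf{153} (2008), 233--250.

\bibitem[RM16]{RM16} S.~L. Rydin Myerson, \emph{Systems of forms in many variables}, D.Phil. thesis, University of Oxford, 2016.

\bibitem[RM18]{RM18} S.~L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. \textbf{213} (2018), 205--235.

\bibitem[RM19]{RM19} S.~L. Rydin Myerson, \emph{Systems of cubic forms in many variables}, J. Reine Angew. Math. \textbf{757} (2019), 309--328.

\bibitem[Sch77]{Sch77} W.~M. Schmidt, \emph{Small fractional parts of polynomials}, CBMS Regional Conference Series in Mathematics 32, Amer. Math. Soc., 1977.

\bibitem[Sch80]{Sch80} W.~M. Schmidt, \emph{Diophantine inequalities for forms of odd degree}, Adv. Math. \textbf{38} (1980), 128--151.

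\bibitem[vI20]{vI20} J.-W.~M. van Ittersum, \emph{Quantitative results on Diophantine equations in many variables}, Acta Arith. \textbf{194} (2020), 219--240.

\bibitem[Woo98]{Woo98} T.~D. Wooley, \emph{On the local solubility of Diophantine systems}, Compositio Math. \textbf{111} (1998), 149--165.

\end{thebibliography}

\end{document}
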